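\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Nefe}{\Nef^{e}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
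\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}

\begin{document}

\title{A criterion for the cone conjecture on Calabi--Yau surface pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal complex projective surface and $\Delta$ an effective $\bQ$-divisor with $K_X+\Delta\equiv 0$. We determine when $(X,\Delta)$ satisfies the cone conjecture, with no hypothesis on the singularities. The conjecture can fail only if $X$ is rational and $\Delta$ is a nonzero rigid anticanonical divisor. For a log canonical pair of this kind, it holds exactly when the negative curves of $X$ meet the boundary of the minimal resolution in finitely many points. For a log Calabi--Yau surface with singular boundary, it holds exactly when the period point has finite monodromy orbit. These results extend the theorems of Totaro for klt pairs and of J.~Li for the trivial period point.
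\end{abstract}

\maketitle

\section{Introduction}

The nef cone of a Fano variety is rational polyhedral, while that of a Calabi--Yau variety may be round or have infinitely many faces. The cone conjecture of Morrison \cite{M93} and Kawamata \cite{K97} predicts that automorphisms account for the difference.

By a \emph{Calabi--Yau surface pair} $(X,\Delta)$ we mean a normal projective surface $X$ over $\bC$ with an effective $\bQ$-divisor $\Delta$ such that $K_X+\Delta\equiv0$ for Mumford's intersection product. The singularities are arbitrary, and the coefficients of $\Delta$ may exceed one. Let $\Aut(X,\Delta)$ be the group of automorphisms that preserve each component of $\Delta$. We say that \emph{the cone conjecture holds for $(X,\Delta)$} if the image of this group in $GL(N^1(X))$ acts on the nef effective cone $\Nefe(X)$ with a rational polyhedral fundamental domain.

Totaro \cite{T10} proved the conjecture for klt surface pairs. He also observed that it fails for a log canonical pair: the blowup of $\bP^2$ at nine very general points, with the cubic through them. J.~Li \cite{Li25} studied \emph{log Calabi--Yau surfaces with singular boundary}, that is, pairs $(Y,D)$ with $Y$ smooth and $D\in|-K_Y|$ a singular nodal curve. She proved two statements about each deformation type. The cone conjecture holds for the one pair whose period point is trivial, or equivalently whose mixed Hodge structure is split. For a very general pair it holds with the monodromy group $\Adm$ in place of the automorphism group.

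We give a necessary and sufficient condition that applies to every pair. Let $\pi\colon Y\to X$ be the minimal resolution and write $K_Y+D=\pi^*(K_X+\Delta)$, so that $D$ is effective. Call $(X,\Delta)$ \emph{rigid anticanonical} if $X$ is rational, $\Delta\neq0$, the coefficients of $D$ are integers, and no multiple of $D$ moves. For such a pair, set
\[
\Sigma(X,\Delta)=\bigcup_E\ \widetilde E\cap D,
\]
where $E$ runs over the irreducible curves on $X$ with $E^2<0$ that are not components of $\Delta$, and $\widetilde E\subset Y$ is the strict transform. If $X$ is smooth, this is the set of points where the interior $(-1)$-curves meet the boundary. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(X,\Delta)$ be a Calabi--Yau surface pair.
\begin{enumerate}
\item If $(X,\Delta)$ is not rigid anticanonical, then the cone conjecture holds.
\item If $(X,\Delta)$ is rigid anticanonical, then the cone conjecture holds if and only if $\Aut(X,\Delta)$ has finitely many orbits on $\Sigma(X,\Delta)$.
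\item If $(X,\Delta)$ is rigid anticanonical and log canonical, then the cone conjecture holds if and only if $\Sigma(X,\Delta)$ is finite.
\end{enumerate}
\end{theorem}

In Li's setting we find the exact range of both of her statements. Let $\phi\colon\langle D_1,\dots,D_n\rangle^\perp\to\bC^*$ be the period point of $(Y,D)$, and let $\Phi_Y$ be the set of roots $\alpha$ with $\phi(\alpha)=1$. The definitions are recalled in Section~\ref{sec:periods}.

\begin{theorem}\label{thm:periods}
Let $(Y,D)$ be a log Calabi--Yau surface with singular boundary.
\begin{enumerate}
\item The following are equivalent, and they hold whenever $\phi$ has finite order:
\begin{enumerate}
\item the cone conjecture holds for $(Y,D)$;
\item some multiple of $D$ moves, or the interior $(-1)$-curves meet $D$ in finitely many points;
\item the $\Adm$-orbit of $\phi$ is finite.
\end{enumerate}
\item The stabilizer of $\Nef(Y)$ in $\Adm$ acts on $\Nefe(Y)$ with a rational polyhedral fundamental domain if and only if the set $\Phi_Y$ has finitely many $\Adm$-translates.
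\item Suppose that $D$ is negative definite and has at most five components, none of them a $(-1)$-curve. Then the conditions in \textup{(1)} hold if and only if $\phi$ has finite order. Those in \textup{(2)} hold if and only if $\phi$ has finite order or $\Phi_Y=\emptyset$.
\end{enumerate}
\end{theorem}

Li's theorem consists of the case $\phi=1$ of (1) and the case $\Phi_Y=\emptyset$ of (2). Our proof of Theorem~\ref{thm:main} does not use her theorem. The statements about $\Adm$ use its second half.

We mention the closest other work. Li and Torres \cite{LT23} remark that \cite{Li25} gives finite generation of the automorphism group when $\phi$ has finite order. Lazi\'c, Stenger and Xie \cite{LSX26a,LSX26b,LSX26c} study a version of the conjecture with Cremona isometries for klt generalised pairs, and in particular for Sakai surfaces, where $-K_Y$ is nef. They show that it can fail for a non-generic Sakai surface, a phenomenon that also appears in Theorem~\ref{thm:periods}(2). For klt pairs of any dimension, Serebrennikov \cite{Se26} proves that polarizations of given degree form finitely many orbits, and Xu \cite{X26} proves the conjecture in the rationally connected case, assuming good minimal models. We caution that Theorem~\ref{thm:main}(1) applies to every Coble surface, and so disagrees with \cite[Example 6.10]{DZ01} as we understand it. Example~\ref{ex:coble} treats that configuration separately.

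We reduce the conjecture to a count of polarizations, by the method of Sterk \cite{S85}, Markman--Yoshioka \cite{MY15} and Amerik--Verbitsky \cite{AV17}. The use of Mordell--Weil groups and of index one covers follows Totaro \cite{T10}; see also \cite{OS01,G25} for finite quotients. Outside the klt case the index one cover is a ruled surface whose anticanonical divisor need not be reduced. We construct automorphisms of the cover that restrict to the identity on this divisor, and this property lets us transfer them to $Y$.

Sections~\ref{sec:background} and~\ref{sec:tools} contain preliminary results. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Theorem~\ref{thm:periods} in Section~\ref{sec:periods}. In Section~\ref{sec:examples} we show that the log canonical hypothesis in Theorem~\ref{thm:main}(3) is needed, and that a split mixed Hodge structure does not imply the cone conjecture in any dimension above two.

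\section{BACKGROUND}\label{sec:background}

For a normal projective surface $X$, let $\Num(X)$ be the lattice of Cartier divisors modulo numerical equivalence. It has signature $(1,\rho(X)-1)$, and $N^1(X)=\Num(X)\otimes\bR$. The cone $\Nefe(X)$ is the intersection of $\Nef(X)$ with the cone generated by effective Cartier divisors. A \emph{negative curve} is an irreducible curve of negative self-intersection. We write $\kappa(D)$ for the Iitaka dimension of $D$. For $Y$ smooth and $d>0$, put
\[
\cP_d(Y)=\{H\in\Num(Y)\mid H\text{ is nef and }H^2=d\}.
\]

\begin{lemma}\label{lem:basic}
Let $(Y,D)$ be a Calabi--Yau surface pair with $Y$ smooth.
\begin{enumerate}
\item A negative curve $C\not\subset\Supp D$ is a $(-1)$-curve with $D\cdot C=1$ or a $(-2)$-curve disjoint from $D$. In particular, the self-intersections of curves on $Y$ are bounded below.
\item For fixed $d$, the classes in $\cP_d(Y)$ have bounded degree on each component of $D$.
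\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from adjunction, since $K_Y\cdot C=-D\cdot C\le0$. For (2), Kawamata--Viehweg vanishing gives $0\le h^0(K_Y+H)=\chi(\cO_Y)+\frac12(d-D\cdot H)$.
\end{proof}

If $D\ne0$, then $Y$ is birationally ruled. The irregular case is elementary.

\begin{lemma}\label{lem:irregular}
Let $(Y,D)$ be a Calabi--Yau surface pair, with $Y$ smooth and birationally ruled over a curve of genus $q\ge1$. Then each $\cP_d(Y)$ is finite. If $L\in\Num(Y)$ is nef and nonzero and $L^2=D\cdot L=0$, then $q=1$ and $L$ is the class of an effective $\bQ$-divisor.
\end{lemma}

\begin{proof}
Let $L\in\Num(Y)$ be nef, let $F$ be a fiber of the ruling, and put $a=L\cdot F$. Since $K_Y\cdot F=-2$, the $(-1)$-curves in a reducible fiber have total multiplicity at least two. So one of them has degree at most $a/2$. Contract it, push $L$ forward, and repeat. We reach one of the finitely many relatively minimal models $Y\to Y_0$.

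Let $\sigma$ be the pullback of $-\frac12K_{Y_0}+(q-1)F$, so that $\sigma^2=0$ and $\sigma\cdot F=1$. Let $e_i$ be the total transforms of the exceptional curves. Then $L=a\sigma+bF-\sum m_ie_i$ with integers $0\le m_i\le a/2$. We have $L^2=2ab-\sum m_i^2$ and $-K_Y\cdot L=2b-(2q-2)a-\sum m_i$, and therefore
\[
L^2=a(-K_Y\cdot L)+(2q-2)a^2+\sum m_i(a-m_i).
\]
Each term on the right is nonnegative, and each nonzero term is at least $a/2$. If $L^2=d>0$, then $0<a\le2d$, the $m_i$ are bounded, and $b$ is determined by the other data. If $L\ne0$ and $L^2=K_Y\cdot L=0$, then $a>0$, $q=1$, all $m_i$ vanish, and $b=0$. So $L$ is a positive multiple of the pullback of $-K_{Y_0}$, which is the class of the image of $D$.
\end{proof}

\begin{lemma}\label{lem:nefe}
Let $(X,\Delta)$ be a Calabi--Yau surface pair with $D\ne0$. Then $\Nefe(X)$ is the cone generated by the nef classes in $\Num(X)$.
\end{lemma}

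\begin{proof}
In the cone generated by finitely many effective Cartier divisors, nefness is tested on their components. So $\Nefe(X)$ is generated by integral nef classes.

Conversely, let $L\not\equiv0$ be a nef Cartier divisor. For $k>0$ we have $h^2(kL)=h^0(K_X-kL)=0$, and hence
\[
h^0(X,kL)\ge\chi(\cO_X)+\tfrac12(k^2L^2+kD\cdot\pi^*L).
\]
So a multiple of $L$ is effective unless $L^2=D\cdot\pi^*L=0$ and $\chi(\cO_X)\le0$. In that case $Y$ is irregular, because $\chi(\cO_X)=\chi(\cO_Y)+\operatorname{length}R^1\pi_*\cO_Y$. By Lemma~\ref{lem:irregular}, $\chi(\cO_Y)=0$ and $\pi^*L$ is the class of an effective $\bQ$-divisor. Thus $X$ has rational singularities, so it is $\bQ$-factorial, and we push this divisor forward.
\end{proof}

\begin{definition}
An \emph{anticanonical pair} $(V,D)$ is a smooth rational projective surface $V$ with a divisor $D\in|-K_V|$. We regard $D$ as a scheme, which need not be reduced. We write $\Pic^0(D)$ for the group of line bundles of degree zero on every component. It is a connected algebraic group with Lie algebra $H^1(\cO_D)$ \cite[\S9.2]{BLR90}.
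\end{definition}

\begin{lemma}\label{lem:anti}
Let $(V,D)$ be an anticanonical pair.
\begin{enumerate}
\item $H^1(\cO_D)$ is canonically dual to the line $H^0(K_V+D)$. In particular, $\dim\Pic^0(D)=1$.
\item If $C\subset V$ is a smooth rational curve, then $H^0(\cO_V(C))\to H^0(\cO_D(C))$ is bijective.
\item If $\alpha\in\Pic(V)$ is trivial on $D$ and $\alpha\cdot A>0$ for some ample $A$, then $h^0(\alpha)\ge2+\alpha^2/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $H^1(\cO_D)\cong H^2(\cO_V(-D))$ and Serre duality. For (2), the group $H^i(C-D)$ is dual to $H^{2-i}(-C)$, which vanishes for $i=0,1$. In (3), we have $h^2(\alpha)=h^0(-D-\alpha)=0$ and $h^2(\alpha-D)=h^0(-\alpha)=0$. So $H^1(\alpha)$ surjects onto $H^1(\cO_D)$, and $h^0(\alpha)\ge\chi(\alpha)+1$.
\end{proof}

\begin{lemma}\label{lem:semidefinite}
Let $(Y,D)$ be a Calabi--Yau surface pair with $Y$ smooth and rational and $\kappa(D)=0$. Suppose that $\Supp D$ is not negative definite. Then $D$ has integer coefficients. Moreover, there is a nef divisor $f>0$ supported on $D$, orthogonal to all components of $D$, such that $f|_D$ has infinite order in $\Pic^0(D)$.
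\end{lemma}

\begin{proof}
Some nonzero effective divisor supported on $D$ has nonnegative square. Let $f$ be a multiple, with integer coefficients, of the positive part of its Zariski decomposition. If $f\cdot D>0$, then $jf+D$ is big for large $j$, contrary to $\kappa(D)=0$. So $f$ is orthogonal to all components of $D$, and $f^2=0$.

By Riemann--Roch there is a divisor $R\in|K_Y+f|$. Then $R+D\sim_\bQ f$. No multiple of $f$ moves, so $D=f-R$ has integer coefficients. If $kf|_D$ were trivial for some $k>0$, then $kf$ would move by Lemma~\ref{lem:anti}(3).
\end{proof}

\section{TOOLS}\label{sec:tools}

Let $N$ be a lattice of signature $(1,\rho-1)$. Let $\cC$ be a component of $\{x\in N_\bR\mid x^2>0\}$, and let $O^+(N)$ be the group of isometries preserving $\cC$. For an open convex cone $C\subset\cC$, let $C_+$ be the cone generated by $\overline C\cap N$. A \emph{$b$-wall} is a hyperplane $e^\perp$ with $e\in N$ and $-b\le e^2<0$.

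\begin{theorem}\label{thm:looijenga}
\leavevmode
\begin{enumerate}
\item \textup{(\cite[Proposition-Definition 4.1, Application 4.14]{L14})} Suppose that $\Gamma\subset O^+(N)$ preserves $C$, and that $\Gamma\cdot\Pi\supset C$ for some rational polyhedral cone $\Pi\subset C_+$. Then $\Gamma$ acts on $C_+$ with a rational polyhedral fundamental domain.
\item \textup{(\cite[Chapter II]{AMRT}, \cite[\S4]{L14})} The group $O^+(N)$ acts on $\cC_+$ with a rational polyhedral fundamental domain.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Totaro \cite[Theorem 4.1]{T10}}]\label{thm:totaro}
If $(X,\Delta)$ is a klt Calabi--Yau surface pair, then the group of automorphisms preserving $\Delta$ acts on $\Nefe(X)$ with a rational polyhedral fundamental domain.
\end{theorem}

The next lemma is known (cf.\ \cite{MY15}), and we include its short proof.

\begin{lemma}\label{lem:walls}
Let $\Pi\subset\cC_+$ be a rational polyhedral cone with nonempty interior, and let $b,d>0$. Then $\Pi$ contains finitely many $h\in N$ with $h^2=d$, and its interior meets finitely many $b$-walls. In particular, the $b$-walls are locally finite in $\cC$.
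\end{lemma}

\begin{proof}
Let $x_1,\dots,x_k$ be nonzero lattice vectors generating $\Pi$. If $h=\sum\lambda_ix_i$ with $\lambda_i\ge0$, then $h\cdot x_i\ge1$ for all $i$. So $\sum\lambda_i\le d$, which proves the first claim.

If $e^\perp$ meets the interior of $\Pi$, then $e$ takes both signs on the generators. Suppose that $e\cdot x_i=p>0$ and $e\cdot x_j=-q<0$, and put $u=x_i\cdot x_j>0$. The Gram determinant of $e,x_i,x_j$ is nonnegative, and it equals
\[
-e^2\,(u^2-x_i^2x_j^2)-(qx_i+px_j)^2.
\]
Hence $2pqu\le bu^2$. This bounds $e\cdot x_l$ for every $l$, and leaves finitely many $e$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $(X,\Delta)$ be a Calabi--Yau surface pair with $D\ne0$. Let $\Gamma$ be a group of isometries of $N=\Num(X)$ preserving $\Nef(X)$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ acts on $\Nefe(X)$ with a rational polyhedral fundamental domain;
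\item for each $d>0$, it has finitely many orbits on the nef classes in $N$ of square $d$;
\item for each $d>0$, it has finitely many orbits on the ample classes in $N$ of square $d$.
\end{enumerate}
If these hold, $X$ is $\bQ$-factorial, and $\Gamma$ is induced by automorphisms, then $\Gamma$ has finitely many orbits on the negative curves of $X$.
\end{proposition}

In particular, (1) is unchanged when $\Gamma$ is replaced by a subgroup of finite index.

\begin{proof}
Lemma~\ref{lem:walls} shows that (1) implies (2), and (2) clearly implies (3).

Assume (3). The degree on a curve $C\subset X$ is given by pairing with a vector $c$ of the dual lattice $N^\vee$, namely the orthogonal projection of the strict transform $\widetilde C$. The orthogonal complement of $N$ in $\Num(Y)$ is negative definite, so $c^2\ge\widetilde C^2$. By Lemma~\ref{lem:basic} there is a number $b$ such that each $c$ is either positive on $\cC$ or defines a $b$-wall.

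Cut a fundamental domain for $O^+(N)$ on $\cC_+$ along the finitely many $b$-walls that meet its interior. This gives rational polyhedral cones $\Pi_1,\dots,\Pi_s$. Choose $h_k\in N$ in the interior of $\Pi_k$. Let $g\in O^+(N)$. No $b$-wall meets the interior of $g\Pi_k$. So if $g\Pi_k$ meets the ample cone, then $g\Pi_k\subset\Nef(X)$ and $gh_k$ is ample. By (3), and because $h_k$ has finite stabilizer, such elements $g$ form finitely many cosets $\Gamma g$. Thus the ample cone is covered by the $\Gamma$-translates of finitely many rational polyhedral subcones of $\Nef(X)$. Applying Theorem~\ref{thm:looijenga}(1) to their convex hull and using Lemma~\ref{lem:nefe}, we get (1).

Finally, let $\Pi$ be a fundamental domain and $E$ a negative curve. For $H$ an ample real class, $H-(H\cdot E/E^2)E$ is nef and big, and these classes fill an open subset of $E^\perp$. Choose one that lies on no other rational hyperplane. One of its translates lies in $\Pi$, and it lies on the boundary of $\Pi$ because it is not ample. So a translate of $E^\perp$ is spanned by a facet of $\Pi$. The hyperplane $E^\perp$ determines $E$, and the last claim follows.
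\end{proof}

We need a Torelli theorem that allows a nonreduced boundary. For nodal boundary see \cite{L81} and \cite[Theorem 1.8]{GHK15}, and for plane cubics see \cite{Mc07}. The description of arbitrary anticanonical pairs by the restriction map to $\Pic(D)$ appears in work of Rains; see \cite{R13}. We prove the version that we use.

\begin{proposition}\label{prop:torelli}
Let $(V,D)$ and $(V',D')$ be anticanonical pairs, and let $\iota\colon D\to D'$ be an isomorphism of schemes. Let $\theta\colon\Pic(V')\to\Pic(V)$ be an isometry such that
\begin{enumerate}
\item $\theta(\Nef(V'))=\Nef(V)$;
\item $\theta[\iota(D_i)]=[D_i]$ for each component $D_i$ of $D$;
\item $\theta(x)|_D\cong\iota^*(x|_{D'})$ for all $x\in\Pic(V')$.
\end{enumerate}
Then $\iota$ extends to a unique isomorphism $\gamma\colon V\to V'$ with $\gamma^*=\theta$.
\end{proposition}

\begin{proof}
By (2), $\theta$ preserves canonical classes. By (1) it then matches the classes of $(-1)$-curves, since these span the $K$-negative extremal rays of negative square. We use induction on the Picard number.

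Suppose that there are no $(-1)$-curves. Then $V$ and $V'$ are both $\bP^2$, or both the same Hirzebruch surface $\mathbb F_e$. For $\bP^2$, the claim follows from Lemma~\ref{lem:anti}(2) applied to a line. For $\mathbb F_e$, let $F$ be a fiber and $\sigma$ a section with $\sigma^2=-e$, and let $F',\sigma'$ correspond to them under $\theta$. Choose isomorphisms as in (3) for $F'$ and $\sigma'$. By Lemma~\ref{lem:anti}(2), they identify the spaces $H^0(F)$, $H^0(\sigma)$ and $H^0(\sigma+eF)$ with their counterparts on $V'$. The identifications respect the product $H^0(\sigma)\otimes\operatorname{Sym}^eH^0(F)\to H^0(\sigma+eF)$. So they take a system of Cox coordinates on $V'$ to one on $V$, and this defines $\gamma$. Any extension of $\iota$ inducing $\theta$ arises in this way. Since $h^0(\cO_D)=1$, the two chosen isomorphisms are unique up to scalars, which do not affect $\gamma$.

Now let $E\subset V$ and $E'\subset V'$ be corresponding $(-1)$-curves. Let $p\colon V\to\bar V$ contract $E$, put $\bar D=p_*D$, and do the same on $V'$. Since $Rp_*\omega_V=\omega_{\bar V}$, we have $p_*\cO_D=\cO_{\bar D}$. In particular, $\Pic(\bar D)\to\Pic(D)$ is injective. If $E\subset D$, then $\iota(E)=E'$ by (2). Otherwise $E\cap D$ is one point. It is the zero locus of the unique section of $\cO_D(E)$ up to scale, so $\iota$ takes it to $E'\cap D'$. In both cases $\iota$ descends to an isomorphism $\bar D\to\bar D'$ that matches the centers of the two blowups. The hypotheses descend as well. By induction we obtain a unique isomorphism $\bar V\to\bar V'$. It lifts to $\gamma\colon V\to V'$ with $\gamma^*=\theta$ and $\gamma(D)=D'$.

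It remains to show that $u=\iota^{-1}\circ\gamma|_D$ is the identity. It is an automorphism of $D$ over $\bar D$, so we may assume that $E\subset D$. Let $L$ be a pullback from $\bar V$ such that $L-E$ is very ample. Then $u$ acts trivially on $H^0(\cO_D(L))$. Choose an isomorphism $u^*\cO_D(E)\cong\cO_D(E)$. By Lemma~\ref{lem:anti}(2), $u$ multiplies the canonical section $s$ of $\cO_D(E)$ by a scalar. The kernel of $s\colon\cO_D(L-E)\to\cO_D(L)$ is $\cO_E(L-D)\cong\cO_{\bP^1}(-1)$, so this map is injective on global sections. Hence $u$ acts on $H^0(\cO_D(L-E))$ by a scalar. These sections embed $D$, so $u$ is the identity.
\end{proof}

\begin{corollary}\label{cor:torelli}
Let $(V,D)$ be an anticanonical pair. Let $\theta$ be an isometry of $\Pic(V)$ that fixes the class of each component of $D$ and satisfies $\theta(x)|_D\cong x|_D$ for all $x$. If $\theta$ takes some ample class $A$ to an ample class, then $\theta$ is induced by a unique automorphism of $V$ that restricts to the identity on $D$.
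\end{corollary}

\begin{proof}
We must show that $\theta$ preserves the nef cone. The hypotheses also hold for $\theta^{-1}$, so it suffices to show that $\theta(C)$ is pseudoeffective for every irreducible curve $C\not\subset D$. We have $\theta(C)\cdot\theta(A)>0$, which settles the case $C^2\ge0$. If $C$ is a $(-1)$-curve, then $\chi(\theta(C))=1$ and $h^2(\theta(C))=0$. If $C$ is a $(-2)$-curve disjoint from $D$, we apply Lemma~\ref{lem:anti}(3).
\end{proof}

\begin{proposition}\label{prop:orbits}
Let $(V,D)$ be an anticanonical pair and $G$ a finite group of automorphisms of $V$ preserving $D$. Let $\cB$ be a finite set of curves that includes the components of $D$. Let $\cA$ be the group of automorphisms of $V$ that commute with $G$, restrict to the identity on $D$, and fix the class of each curve in $\cB$.

Let $\cS\subset\cP_d(V)$ be a set of $G$-invariant classes, all with the same restriction to $D$ and the same degrees on the curves in $\cB$. Then $\cS$ lies in finitely many $\cA$-orbits.
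\end{proposition}

\begin{proof}
Let $\Gamma$ be the group of isometries $\theta$ of $\Pic(V)$ that commute with $G$, fix the classes of the curves in $\cB$, and satisfy $\theta(x)|_D\cong x|_D$ for all $x$. Let $M$ be the lattice of $G$-invariant classes that are trivial on $D$ and orthogonal to $\cB$. It is even, since it is orthogonal to $K_V$, and $\cS$ lies in one coset of $M$. We first show that $\cS$ lies in finitely many $\Gamma$-orbits. There are three cases.

If $M$ is negative definite, then $\cS$ is finite.

Suppose that $M$ contains a vector of positive square, so that $M^\perp$ is negative definite. An isometry of $M$ that acts trivially on $M^\vee/M$ extends by the identity on $M^\perp$. The extension $\theta$ satisfies $\theta(x)-x\in M$ for all $x\in\Pic(V)$, and it lies in $\Gamma$. These isometries have finite index in $O(M)$. All elements of $\cS$ have the same projection to $M^\perp_\bQ$, so their projections to $M^\vee$ have the same positive square. These projections form finitely many orbits, by Theorem~\ref{thm:looijenga}(2) and Lemma~\ref{lem:walls}.

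In the remaining case $M$ is negative semidefinite, with radical $\bZ f$. For $v\in M$, the transvection
\[
T_v(x)=x+(x\cdot f)v-(x\cdot v)f-\tfrac12v^2(x\cdot f)f
\]
lies in $\Gamma$. The number $c=H\cdot f$ is nonzero and is the same for all $H\in\cS$, and $T_v(H)\equiv H+cv$ modulo $\bZ f$. Now $M/cM$ is finite, and a coset $H+\bZ f$ contains at most one class of square $d$. This settles the third case.

Fix $H\in\cS$, and choose $b$ such that all curves on $V$ have square at least $-b$. The $b$-walls divide $\cC$ into open chambers. Finitely many of these have $H$ in their closure, and we choose one lattice vector $A_i$ in each of them. If $\theta\in\Gamma$ and $\theta(H)$ is nef, then $\theta^{-1}(\Amp(V))$ contains one of these chambers. So some $\theta(A_i)$ is ample. If $\theta(A_i)$ and $\theta'(A_i)$ are both ample, then $\theta'\theta^{-1}$ is induced by an automorphism as in Corollary~\ref{cor:torelli}. By uniqueness this automorphism commutes with $G$, so it lies in $\cA$. Thus $\cS\cap\Gamma H$ lies in finitely many $\cA$-orbits.
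\end{proof}

\section{PROOF OF THE MAIN THEOREM}\label{sec:proof}

In the next two propositions, $(Y,D)$ is a Calabi--Yau surface pair with $Y$ smooth and rational.

\begin{proposition}\label{prop:moving}
If $\kappa(D)\ge1$, then $\Aut(Y,D)$ has finitely many orbits on each $\cP_d(Y)$.
\end{proposition}

\begin{proof}
If $D$ is big, then Lemma~\ref{lem:basic}(2) bounds the degrees of the classes in $\cP_d(Y)$ against a fixed ample class. So $\cP_d(Y)$ is finite.

Let $\kappa(D)=1$. The moving part of some $|kD|$ has square zero, and defines a fibration $Y\to\bP^1$ with connected general fiber $F$. Since $D$ is not big, $D\cdot F=0$. So $D$ is vertical and $F$ has genus one. Let $p\colon Y\to Y_0$ be the relatively minimal model, with fibers $F_z$. By the canonical bundle formula, $K_{Y_0}\equiv-F/m$ for some $m\ge1$. There is no multiple fiber if $m=1$, and there is exactly one, of type ${}_mI_n$, if $m>1$.

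Write $D\equiv D'+F/k$ with $D'$ effective. Then $p_*D'=\sum c_zF_z$ with $0\le c_z<1/m$, and $K_Y+D'=p^*(K_{Y_0}+p_*D')$. So a $p$-exceptional curve $E$ over $F_z$ satisfies
\begin{equation}\label{eq:discrepancy}
\ord_E(K_{Y/Y_0})\le c_z\ord_E(F_z).
\end{equation}

Let $J$ be the group of line bundles of degree zero on the generic fiber. It is a subquotient of $\Pic(Y)$, so it is finitely generated, and it acts on $Y_0$ by translations. We claim that a subgroup of finite index lifts to $Y$. It suffices to check this near each of the finitely many fibers on which points are blown up.

If $F_z$ is the multiple fiber, then $(Y_0,c_zF_z)$ is klt. So only finitely many exceptional divisors satisfy \eqref{eq:discrepancy} \cite[Proposition 2.36]{KM98}. A subgroup of finite index fixes each of them, and hence lifts near $F_z$.

Suppose that $F_z$ is not multiple. We work over a small disc around $z$ with coordinate $t$. There $Y_0$ has a holomorphic section $o$ and a nowhere vanishing bivector field $\beta$. The vector field $\xi=\beta(dt)$ is tangent to the fibers, so it is complete. It vanishes only where $dt$ does. Its flow is therefore transitive on each connected component of the smooth locus of a fiber, and acts by translations on the smooth fibers. Let $\tau\in J$ preserve each component of $F_z$. After shrinking the disc, we find a holomorphic function $h(t)$ such that the time one flow of $h(t)\xi$ takes $o$ to $\tau(o)$. This map agrees with $\tau$, since both are translations on the smooth fibers.

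On $Y$ we write $\xi=(t\beta)(dt/t)$. Along an exceptional curve $E$, the field $t\beta$ vanishes to order $\ord_E(F_z)-\ord_E(K_{Y/Y_0})$. By \eqref{eq:discrepancy} this integer is positive, while $dt/t$ has at most a simple pole. So $\xi$ is holomorphic on the preimage of the disc in $Y$, and the flow of $h(t)\xi$ lifts $\tau$. This proves the claim.

We obtain a subgroup $J_0\subset J$ of finite index that acts on $Y$ and preserves every vertical curve. In particular, $J_0\subset\Aut(Y,D)$. For $H\in\cP_d(Y)$, the number $a=H\cdot F$ is positive and at most $kH\cdot D$. So we may fix $a$ and the degrees of $H$ on all fiber components. Translation by $\tau$ changes the restriction of $H$ to the generic fiber by $\pm a\tau$, and $J/aJ_0$ is finite. So modulo $J_0$ there are finitely many such restrictions. Two classes with the same restriction and the same degrees differ by a rational multiple of $F$. If they have the same square, they are equal.
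\end{proof}

\begin{proposition}\label{prop:fractional}
If $\kappa(D)=0$ and some coefficient of $D$ is not an integer, then $\Aut(Y,D)$ has finitely many orbits on each $\cP_d(Y)$.
\end{proposition}

\begin{proof}
If $(Y,D)$ is klt, this follows from Theorem~\ref{thm:totaro} and Proposition~\ref{prop:criterion}. Assume that it is not klt. By Lemma~\ref{lem:semidefinite}, $\Supp D$ is negative definite.

\medskip\noindent\textbf{Step 1: the cover.}
Let $m\ge2$ be the least positive integer such that $mD$ is integral. Since $\Pic(Y)$ is torsion free, there is a rational $m$-canonical form with divisor $-mD$. Adjoining an $m$-th root $\Omega$ gives a cyclic cover of degree $m$, \'etale outside $\Supp D$. Its group $G$ acts on the $2$-form $\Omega$ by a faithful character. Let $q\colon W\to Y$ be an equivariant resolution of the cover, still \'etale outside $\Supp D$, and put $B=q^{-1}(\Supp D)$. Some nef and big class on $Y$ is orthogonal to $\Supp D$, so $B$ is negative definite. A divisor over $W$ is a pole of $\Omega$ exactly when the divisor below it has discrepancy at most $-1$ for $(Y,D)$.

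Write $\operatorname{div}\Omega=Z-P$, where $Z$ and $P$ are effective, supported on $B$, and without common components. If $Z\ne0$, then some component $E$ of $Z$ has $Z\cdot E<0$. Then $K_W\cdot E<0$, so $E$ is a $(-1)$-curve. Its distinct $G$-translates are disjoint by negative definiteness, and we contract them. Repeating this gives an equivariant morphism $r\colon W\to V$ to a smooth surface on which $\operatorname{div}\Omega=-D_V$ with $D_V$ effective. Only zeros of $\Omega$ are contracted. Since $(Y,D)$ is not klt, $D_V\ne0$. Let $\cB$ be the set of curves in $r(B)$. They are negative curves.

\medskip\noindent\textbf{Step 2: finiteness on the cover.}
By Lemma~\ref{lem:basic}(2), it suffices to consider the classes $H\in\cP_d(Y)$ with fixed degrees on the components of $D$. Put $H_V=r_*q^*H$. The $r$-exceptional class $r^*H_V-q^*H$ is determined by those degrees. Hence $H\mapsto H_V$ is injective. The classes $H_V$ are nef and $G$-invariant, with the same positive square and the same degrees on $\cB$.

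If $V$ is irregular, we are done by Lemma~\ref{lem:irregular}. Otherwise $(V,D_V)$ is an anticanonical pair. The restrictions of the $H_V$ to $D_V$ differ by $G$-invariant elements of $\Pic^0(D_V)$. By Lemma~\ref{lem:anti}(1), $G$ acts nontrivially on this connected one-dimensional group, so it fixes only finitely many elements. By Proposition~\ref{prop:orbits}, the classes $H_V$ lie in finitely many orbits of the group $\cA$ defined there.

\medskip\noindent\textbf{Step 3: descent.}
Since $\cA$ commutes with $G$, it acts on $Y$ by birational maps. It permutes the prime divisors of $Y$ outside $\Supp D$, because these correspond to the $G$-orbits of curves on $V$ outside $\cB$. A component of $D$ with coefficient at least one lies below a component of $D_V$. So $\cA$ preserves it and acts trivially on its function field.

Contract $(-1)$-curves in the support of the boundary until none is left. This gives $Y=Y_l\to\dots\to Y_0$, with boundaries $D^{(i)}$. Every component $C$ of $D^{(0)}$ has $K_{Y_0}\cdot C\ge0$. Suppose that $\gamma\in\cA$ is not a morphism on $Y_0$. In a minimal sequence of blowups resolving $\gamma$, the last $(-1)$-curve maps onto a curve $C\subset Y_0$, and then $K_{Y_0}\cdot C\le-1$. But $\gamma^{-1}$ contracts $C$, so $C$ is a component of $D^{(0)}$. This is a contradiction. Hence $\cA$ acts on $Y_0$ by automorphisms, and it permutes the components of $D^{(0)}$.

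Suppose that a subgroup of finite index acts on $Y_i$ and preserves the components of $D^{(i)}$. The center $y$ of the next blowup satisfies $\operatorname{mult}_yD^{(i)}\ge1$. If $y$ is a singular point of $\Supp D^{(i)}$, its orbit is finite. Otherwise it lies on a component with coefficient at least one, and it is fixed. So a subgroup of finite index lifts to $Y_{i+1}$.

Thus a subgroup of finite index in $\cA$ acts on $Y$ through $\Aut(Y,D)$. The injection $H\mapsto H_V$ is pullback along the rational map $V\dashrightarrow Y$, so it is equivariant. The proposition now follows from Step 2.
\end{proof}

We will use the following remark. If $H$ and $H'$ are ample on $X$ and $\gamma\in\Aut(Y,D)$ takes $\pi^*H$ to $\pi^*H'$, then $\gamma$ preserves the exceptional locus of $\pi$. So it descends to an element of $\Aut(X,\Delta)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
If $D=0$, then $X$ has canonical singularities and Theorem~\ref{thm:totaro} applies. Let $D\neq0$. We check condition (3) of Proposition~\ref{prop:criterion}. Lemma~\ref{lem:irregular} and Propositions~\ref{prop:moving} and~\ref{prop:fractional} do this unless $Y$ is rational, $\kappa(D)=0$, and $D$ is integral. In that case $\Delta=0$, because the pair is not rigid anticanonical. Then $\pi(D)$ is finite, so every line bundle pulled back from $X$ is trivial on $D$. We apply Proposition~\ref{prop:orbits} with $G$ trivial.
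\end{proof}

For the rest of this section, $(X,\Delta)$ is rigid anticanonical and $\Sigma=\Sigma(X,\Delta)$. We have $H^1(\cO_Y)=0$ and $h^2(\cO_X)=h^0(-\Delta)=0$. By the Leray spectral sequence $X$ has rational singularities, so it is $\bQ$-factorial. Also $\Num(X)=\Pic(X)$. Let $\Gamma\subset\Aut(X,\Delta)$ be the subgroup of finite index that preserves each component $D_i$ of $D$. Let $\Lambda\subset\Pic(Y)$ be the orthogonal complement of these components.

Let $E\not\subset\Supp\Delta$ be a negative curve on $X$. By Lemma~\ref{lem:basic}, $\widetilde E$ is either a $(-2)$-curve disjoint from $D$ or a $(-1)$-curve meeting $D$ at one smooth point $p(E)$. In the second case $\cO_D(p(E))$ determines $p(E)$, by Lemma~\ref{lem:anti}(2). The $\pi$-exceptional curves that are not in $D$ are disjoint from $D$. So the coefficients of $\pi^*E$ along the $D_i$ depend only on the numbers $\widetilde E\cdot D_i$. It follows that $\pi^*E|_D\in\Pic(D)\otimes\bQ$ is zero in the first case, and depends only on $p(E)$ in the second.

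The next lemma takes the place of the Engel--Friedman decomposition \cite[Proposition 1.5]{EF21} used in \cite{Li25}.

\begin{lemma}\label{lem:decomposition}
Suppose that $\rho(X)\ge3$, and let $H\in\Pic(X)$ be ample with $H^2=d$. Then $H\equiv t\Delta+\sum e_jE_j$, where the $E_j$ are negative curves with negative semidefinite intersection matrix, $t,e_j\ge0$, and $t+\sum e_j\le d$.
\end{lemma}

\begin{proof}
Run the $K_X$-minimal model program with scaling of $H$. This is possible on any $\bQ$-factorial projective surface \cite[Theorems 3.2 and 3.3]{Fu12}. Since $K_X\equiv-\Delta$ is not pseudoeffective, it ends with a birational morphism $X\to X'$ and a Mori fiber space $X'\to T$. For some $t>0$, the class $H+tK_X$ is the sum of an effective divisor exceptional over $X'$ and a nef class pulled back from $T$. If $T$ is a curve, then $X\to T$ has a reducible fiber because $\rho(X)\ge3$, and we represent the nef class by a multiple of that fiber. This gives the decomposition. Intersecting it with $H$ gives the last inequality.
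\end{proof}

\begin{lemma}\label{lem:infiniteorbit}
Suppose that $\Gamma$ has an infinite orbit on $\Sigma$. Then $\Supp D$ is negative definite and $\Gamma$ acts on $\Pic^0(D)$ through an infinite group. Consequently $\Pic^0(D)\cong(\bC,+)$, and $(X,\Delta)$ is not log canonical.
\end{lemma}

\begin{proof}
Suppose that $\Supp D$ is not negative definite, and take $f$ as in Lemma~\ref{lem:semidefinite}. The group $\Gamma$ fixes the element $f|_D$ of infinite order, so it acts trivially on $\Pic^0(D)$. A subgroup of finite index acts trivially on the negative definite space $f^\perp_\bQ/\bQ f$. Let $\gamma$ lie in this subgroup. For $x\in\Lambda$ we have $\gamma^*x=x+cf$, and restriction to $D$ shows that $c=0$. Now $\Lambda$ and the $D_i$ span $f^\perp_\bQ$, because their common orthogonal complement is the isotropic line $\bQ f$. So $\gamma^*$ is trivial on $f^\perp$. For $y\notin f^\perp$ we then have $\gamma^*y=y+cf$, and comparing squares gives $c=0$. Thus $\Gamma$ acts on $\Pic(Y)$ through a finite group. Its orbits on negative curves are then finite, contrary to the hypothesis.

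So $\Supp D$ is negative definite. Let $k$ be the absolute value of $\det(D_i\cdot D_j)$, and suppose that $\gamma\in\Gamma$ acts trivially on $\Pic^0(D)$. For $p\in\Sigma$, the bundle $\cO_D(kp)$ lies in the group generated by $\Pic^0(D)$ and the $\cO_D(D_i)$, so $\gamma$ fixes it. Hence $\cO_D(\gamma(p)-p)$ is $k$-torsion, which leaves finitely many possibilities for $\gamma(p)$. So the elements of $\Gamma$ acting trivially on $\Pic^0(D)$ form a subgroup of infinite index.

An elliptic curve and $\bC^*$ have finitely many automorphisms as algebraic groups, so $\Pic^0(D)\cong\bC$. If the pair were log canonical, then $D$ would be reduced and nodal, and $\Pic^0(D)$ would have no additive part.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and (3)]
By Lemma~\ref{lem:infiniteorbit}, (3) follows from (2). If the cone conjecture holds, then there are finitely many orbits of negative curves by Proposition~\ref{prop:criterion}, and so finitely many orbits on $\Sigma$.

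Conversely, suppose that $\Gamma$ has finitely many orbits on $\Sigma$. We show that it has finitely many orbits on the ample classes $H\in\Pic(X)$ with $H^2=d$. If $\rho(X)\le2$, these classes are finite in number, since $H\cdot\Delta$ is bounded and at most two classes have given values of $H^2$ and $H\cdot\Delta$. So assume that $\rho(X)\ge3$.

\medskip\noindent\textbf{Case 1: $\Sigma$ is finite.}
Let $R$ be the image of $\Pic(X)$ in $\Pic(D)$, a finitely generated group. The negative curves of $X$ have finitely many images in $R\otimes\bR$. By Lemma~\ref{lem:decomposition}, the images of the classes $H$ lie in a bounded subset of $R\otimes\bR$. So $\pi^*H|_D$ takes finitely many values, and we apply Proposition~\ref{prop:orbits} with $G$ trivial.

\medskip\noindent\textbf{Case 2: $\Sigma$ is infinite.}
Then Lemma~\ref{lem:infiniteorbit} applies. Define a $\bQ$-linear map $\psi\colon\Pic(X)_\bQ\to\Pic^0(D)\cong\bC$ by projecting $\pi^*x$ orthogonally to $\Lambda_\bQ$ and restricting to $D$. We have $\psi\circ\gamma^*=\delta(\gamma)\psi$, where $\delta\colon\Gamma\to\bC^*$ has infinite image. For a negative curve $E$, the value $\psi(E)$ depends only on $p(E)$ when this point is defined, and is zero otherwise. Distinct points on the same component of $D$ give distinct values, so $\psi\ne0$.

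The numbers $\delta(\gamma)$ are therefore algebraic of degree at most $\rho(X)$. So some $\delta(\gamma_0)$ is not a root of unity, and $\gamma_0^*$ has spectral radius $\lambda>1$ by Kronecker's theorem. Since the signature is $(1,\rho(X)-1)$, the eigenvalues $\lambda^{\pm1}$ are simple and all others have modulus one. Let $S\subset\Pic(X)_\bQ$ be the kernel of the minimal polynomial of $\lambda$ evaluated at $\gamma_0^*$. Then $S$ is irreducible under $\gamma_0^*$, and $S_\bR$ contains isotropic eigenvectors $\xi_\pm$ for $\lambda^{\pm1}$. On the negative definite space $S^\perp$, the map $\gamma_0^*$ has finite order.

It follows that $\psi$ vanishes on $S^\perp$ and is injective on $S$. Hence $\Gamma$ preserves $S$ and acts on it through an abelian group. In particular, it preserves the lines $\bR\xi_\pm$. We may take $\xi_\pm$ to be nef, as limits of the ample classes $\lambda^{-k}(\gamma_0^*)^{\pm k}A$, and we scale them so that $\xi_+\cdot\xi_-=1$. Put $u(x)=x\cdot\xi_+$ and $v(x)=x\cdot\xi_-$. Both vanish on $\Delta$. The product $u(x)v(x)$ is $\Gamma$-invariant, and for rational $x$ it depends only on $\psi(x)$. So it takes finitely many values on negative curves.

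Let $x^\circ$ be the projection of $x$ to the negative definite space $\langle\xi_+,\xi_-\rangle^\perp$. For negative curves $E$, the numbers $-(E^\circ)^2=2u(E)v(E)-E^2$ are bounded. Now decompose $H$ as in Lemma~\ref{lem:decomposition}. The numbers $E_i\cdot E_j$ are bounded, by semidefiniteness and Lemma~\ref{lem:basic}(1). So
\[
u(E_i)v(E_j)+u(E_j)v(E_i)=E_i\cdot E_j-E_i^\circ\cdot E_j^\circ
\]
is bounded independently of $H$. Hence $u(H)v(H)=\sum e_ie_ju(E_i)v(E_j)$ is bounded. After applying a power of $\gamma_0$, we may assume that $H\cdot(\xi_++\xi_-)$ is bounded. Since $\xi_++\xi_-$ has positive square, only finitely many classes $H$ of square $d$ remain.
\end{proof}

\section{PERIOD POINTS AND MONODROMY}\label{sec:periods}

Let $(Y,D)$ be a log Calabi--Yau surface with singular boundary, and let $\Lambda=\langle D_1,\dots,D_n\rangle^\perp$. An orientation of the cycle $D$ identifies $\Pic^0(D)$ with $\bC^*$. The \emph{period point} $\phi\colon\Lambda\to\bC^*$ is restriction to $D$.

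Let $Y_{gen}$ be a very general deformation of the pair, and identify its Picard group with $\Pic(Y)$ by parallel transport. The group $\Adm$ consists of the isometries that fix each $[D_i]$ and preserve $\Nef(Y_{gen})$. It is the monodromy group \cite[Theorem 5.15]{GHK15}. A \emph{root} is a class $\alpha\in\Lambda$ with $\alpha^2=-2$ such that $\alpha^\perp$ meets $\Amp(Y_{gen})$. Let $W_Y$ be the group generated by the reflections in the $(-2)$-curves in $Y\setminus D$. We use the following results.

\begin{theorem}\label{thm:ghk}
\leavevmode
\begin{enumerate}
\item \textup{(\cite[Theorem 3.2, Proposition 3.4]{GHK15})} The set $\Phi_Y$ is the union of the $W_Y$-orbits of the $(-2)$-curves in $Y\setminus D$. The group $W_Y$ lies in $\Adm$. It acts simply transitively on the chambers cut out in $\Amp(Y_{gen})$ by the hyperplanes $\alpha^\perp$ with $\alpha\in\Phi_Y$. One of these chambers is $\Amp(Y)$.
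\item \textup{(\cite[Theorems 1.8 and 5.1]{GHK15})} The isometries induced by orientation preserving elements of $\Aut(Y,D)$ are the elements of $\Adm$ that preserve $\Amp(Y)$ and $\phi$.
\item \textup{(\cite[Theorem 1.1(2)]{Li25})} The group $\Adm$ acts on $\Nefe(Y_{gen})$ with a rational polyhedral fundamental domain.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:index}
Let $\Gamma\subset\Adm$ preserve $\Amp(Y)$. Then $\Gamma$ normalizes $W_Y$ and preserves $\Phi_Y$. It acts on $\Nefe(Y)$ with a rational polyhedral fundamental domain if and only if $W_Y\Gamma$ has finite index in $\Adm$.
\end{lemma}

\begin{proof}
The group $\Gamma$ permutes the classes of the $(-2)$-curves in $Y\setminus D$, which gives the first claim.

Suppose that the index is finite. By Theorem~\ref{thm:ghk}(3) and Proposition~\ref{prop:criterion}, $W_Y\Gamma$ has finitely many orbits on the integral classes of square $d$ in $\Amp(Y_{gen})$. Two classes in $\Amp(Y)$ that are equivalent under $W_Y\Gamma$ are equivalent under $\Gamma$, by simple transitivity. So Proposition~\ref{prop:criterion} gives a fundamental domain.

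Conversely, suppose that a fundamental domain exists. Choose an integral class $h\in\Amp(Y_{gen})$ that is orthogonal to no root. For each $g\in\Adm$, there is $w\in W_Y$ such that $wgh$ is ample on $Y$. These classes have square $h^2$, so they form finitely many $\Gamma$-orbits. Since $h$ has finite stabilizer, $W_Y\Gamma$ has finite index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
The equivalence of (1a) and (1b) is a case of Theorem~\ref{thm:main}.

Let $\Gamma_1$ be the stabilizer of $\Amp(Y)$ in $\Adm$, and let $\Gamma_0\subset\Gamma_1$ be the stabilizer of $\phi$. An element of $\Adm$ that preserves $\Phi_Y$ permutes the chambers. So the stabilizer of $\Phi_Y$ in $\Adm$ is $W_Y\Gamma_1$. Since $W_Y$ fixes $\phi$, the stabilizer of $\phi$ is $W_Y\Gamma_0$. By Theorem~\ref{thm:ghk}(2), $\Gamma_0$ has index at most two in the image of $\Aut(Y,D)$. Lemma~\ref{lem:index} now gives (2) and the equivalence of (1a) and (1c). There are finitely many period points of any given finite order, so these satisfy (1c).

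In the situation of (3), $\Lambda$ is hyperbolic and has a basis of roots with connected Dynkin diagram (\cite[Chapter I]{L81}; see also \cite[Section 5]{Li25}). An irreducible Coxeter group whose form is nondegenerate and indefinite is Zariski dense in the orthogonal group \cite{BH04}. So every subgroup $\Gamma\subset\Adm$ of finite index acts irreducibly and nontrivially on $\Lambda_\bQ$. If $\Gamma$ fixes $\phi$, then $\ker\phi$ contains $\gamma x-x$ for all $\gamma\in\Gamma$ and $x\in\Lambda$. These vectors span $\Lambda_\bQ$, so $\phi$ has finite order. If $\Gamma$ preserves $\Phi_Y$, then $\Phi_Y$ is empty or spans $\Lambda_\bQ$, and in the second case $\phi$ again has finite order. The converse implications are immediate.
\end{proof}

\section{EXAMPLES}\label{sec:examples}

\begin{example}[Coble surfaces]\label{ex:coble}
Let $Y$ be a smooth rational surface with $|-K_Y|=\emptyset$ and $|-2K_Y|\neq\emptyset$. By Theorem~\ref{thm:main}(1) and Proposition~\ref{prop:criterion}, $\Aut(Y)$ has finitely many orbits on the negative curves of $Y$. As we understand it, \cite[Example 6.10]{DZ01} asserts the opposite for a surface with $R_1+\dots+R_4+2R_5\in|-2K_Y|$, and \cite{T10} quotes it as a log canonical counterexample. We have not located the source of the discrepancy. We therefore spell out our argument for this configuration, where it is short.

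Let the $R_i$ be smooth rational curves, with $R_1,\dots,R_4$ disjoint and each meeting $R_5$ transversally once. The double cover $V\to Y$ branched along $R_1+\dots+R_4$ is smooth. The preimage $C$ of $R_5$ is a smooth elliptic curve in $|-K_V|$. By Lemma~\ref{lem:irregular} we may assume that $V$ is rational. The restriction to $C$ of a class from $Y$ is pulled back from $R_5\cong\bP^1$, so it is determined by its degree. Proposition~\ref{prop:orbits} applies with $G$ the covering group, and here it needs only the classical Torelli theorem for a smooth anticanonical curve. The automorphisms it provides descend to $Y=V/G$. So $\cP_d(Y)$ consists of finitely many orbits, and Proposition~\ref{prop:criterion} applies.
\end{example}

The next example shows that Theorem~\ref{thm:main}(3) needs the log canonical hypothesis. It uses McMullen's idea \cite{Mc07} of choosing an eigenvector as the period of a cuspidal cubic.

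\begin{example}
Take distinct smooth points $p$ and $q$ of a cuspidal plane cubic. Blow up three times at $p$ and seven times at $q$, always along the cubic. We get an anticanonical pair $(Y,D)$ with $D^2=-1$. Let $h,e_1,\dots,e_{10}$ be the usual basis of $\Pic(Y)=\bZ K_Y\oplus\Lambda$. The eight exceptional $(-2)$-curves span a primitive sublattice $R$ of type $A_2+A_6$ in the unimodular lattice $\Lambda$. Contracting them gives a rigid anticanonical pair $(X,\Delta)$.

The complement $S$ of $R$ in $\Lambda$ has signature $(1,1)$ and determinant $-21$. So its isotropic lines are irrational. Let $\xi$ span one of them. The classes $h-e_1-e_2-e_3$ and $e_3-e_4$ form a basis of $\Lambda/R$, and their restrictions to $D$ are affine coordinates on the space of pairs $(p,q)$. So we can choose $p$ and $q$ such that the restriction map $\Lambda\to\Pic^0(D)\cong\bC$ is $x\mapsto x\cdot\xi$. Its kernel is $R$, and hence $Y$ has no further $(-2)$-curves.

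Choose $\theta\in O^+(S)$ acting trivially on $S^\vee/S$, with $\theta\xi=\lambda\xi$ and $\lambda>1$. Extend it by the identity on $R$ and $K_Y$. If $E$ is a $(-1)$-curve, then $E+D$ is nef and nonzero. So $h^2(\theta^{\pm1}E)=h^0(-\theta^{\pm1}(E+D))=0$, and $\theta^{\pm1}E$ is effective. Thus $\theta$ preserves $\Nef(Y)$. Identify the smooth locus of $D$ with $\bC$ so that $K_Y|_D=\cO_D(0)$. Proposition~\ref{prop:torelli}, with $\iota$ the appropriate one of the scalings by $\lambda^{\pm1}$, shows that $\theta$ is induced by an automorphism. It descends to $X$.

For ample $H\in\Pic(X)$ of square $d$, the number $K_X\cdot H$ is bounded. So the projection of $H$ to $S^\vee$ has one of finitely many positive squares, and such vectors form finitely many $\theta$-orbits. Hence the cone conjecture holds for $(X,\Delta)$. On the other hand, $e_{10}$ has square $-1/7$ on $X$, so $q\in\Sigma(X,\Delta)$. Since $e_{10}-K_Y\notin R$, we have $q\ne0$. So the orbit of $q$ is infinite.
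\end{example}

Finally, the restriction to surfaces is essential. The construction below is the projective bundle construction of Cutkosky \cite{C86}.

\begin{example}
For each $n\ge3$ we construct a smooth projective $n$-fold $Y$ with a simple normal crossing divisor $D\in|-K_Y|$ that has a zero-dimensional stratum. The mixed Hodge structure on $H^*(Y\setminus D,\bQ)$ is split, but the cone conjecture fails for $(Y,D)$.

Let $(S,B)$ be a log Calabi--Yau surface with trivial period point whose boundary is a cycle of seven $(-2)$-curves. It is an elliptic surface with infinitely many sections (\cite[Example 5.3]{GHK15}, \cite[Section 3]{LT23}), so $\Nef(S)$ is not polyhedral. Let $A$ be ample on $S$, and put
\[
Y=\bP_S(\cO\oplus A)\times(\bP^1)^{n-3}.
\]
Let $D$ be the sum of the preimages of $B$, of the two distinguished sections, and of the points $0$ and $\infty$ of each factor $\bP^1$. Then $K_Y+D\sim0$.

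We have $Y\setminus D=U'\times(\bC^*)^{n-3}$, where $U'$ is a $\bC^*$-bundle over $U=S\setminus B$. The groups $H^1(U,\bQ)$ and $H^3(U,\bQ)$ vanish, because the components of $B$ are linearly independent and $B$ is connected. By the Gysin sequence, $H^1(U')\subset\bQ(-1)$, the group $H^2(U')$ is a quotient of $H^2(U)$, and $H^3(U')\cong H^2(U)(-1)$. The higher groups vanish. Since $H^2(U)$ is a direct sum of Tate structures, so is $H^*(Y\setminus D,\bQ)$.

An automorphism that preserves each component of $D$ preserves a stratum isomorphic to $S$, together with the ample class $A$ on it, which is the restriction of a component of $D$. So $\Aut(Y,D)$ acts on $N^1(S)$ through a finite group. A class on $Y$ is determined by its restriction to this stratum and its degrees on the one-dimensional strata. Hence $\Aut(Y,D)$ acts on $N^1(Y)$ through a finite group. A rational polyhedral fundamental domain would then make $\Nef(Y)$ polyhedral. This is impossible, because $\Nef(S)$ is a linear section of $\Nef(Y)$.
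\end{example}

We do not know a criterion that replaces Theorem~\ref{thm:main} in higher dimensions.

\end{document}
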